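\documentclass[12pt]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{lemma}{Lemma}
\newtheorem*{thm}{Theorem}

\newcommand{\h}{\mathbb{H}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\df}{def}

\begin{document}

\title{Negatively curved manifolds with no small triangulations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct closed $5$-manifolds with sectional curvature in $[-1,0)$ for which the number of simplices in any triangulation is exponential in the volume. In every odd dimension $n\ge5$ the worst case lies between two exponentials of powers of the volume. A linear bound fails in these dimensions even when the curvature is arbitrarily close to $-1$.
\end{abstract}

\maketitle

The thick part of a closed manifold with sectional curvature $-1\le K<0$ can be cut into simplices of uniform size and shape, whose number is then at most a constant times the volume. For hyperbolic manifolds this is a theorem of Breslin \cite{Breslin}. What remains is a union of Margulis tubes, and one would like to know whether the linear bound extends across them. In dimension three it does not, because of Dehn filling. In higher dimensions the known results point the other way. There are finitely many diffeomorphism types of bounded volume \cite{Gromov}, and the Betti numbers grow at most linearly with the volume \cite{BGS}. So does the logarithm of the torsion in homology, and there are at most $v^{Cv}$ homotopy types of volume at most $v$ \cite{BaGeSa}. These are the conclusions that a triangulation of linear size would give.

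We show that in odd dimensions no such triangulation need exist, and that the failure can be exponential. Let $\Delta(M)$ be the least number of $n$-simplices in a simplicial complex homeomorphic to the closed $n$-manifold $M$. The triangulation need not be geodesic, smooth or PL. Let $\Delta_n(v)$ be the supremum of $\Delta(M)$ over closed connected Riemannian $n$-manifolds with $-1\le K<0$ and $\vol(M)\le v$.

\begin{thm}
Let $n\ge5$ be odd.
\begin{enumerate}
\item There are constants $c,C>0$ such that, for all large $v$,
\[
\exp\bigl(c\,v^{1/(n-3)}\bigr)\le\Delta_n(v)\le\exp\bigl(C\,v^{4/(n-3)}\bigr).
\]
In dimension five, $\Delta_5(v)\ge e^{cv}$.
\item For every $p>1$ there are $\delta>0$ and closed $n$-manifolds $M$ of arbitrarily large volume with $-1\le K\le-\delta$ and $\Delta(M)\ge\vol(M)^p$.
\item If $p<\frac{n-1}{n-3}$, then \textup{(2)} holds for every $\delta\in(0,1)$.
\end{enumerate}
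\end{thm}

The lower bounds are the main result. To our knowledge, no superlinear example was known in any dimension above three. For locally symmetric manifolds, Gelander \cite{Gelander} conjectured a linear bound up to homotopy, and Fr\k{a}czyk, Hurtado and Raimbault \cite{FHR} proved it in the arithmetic case. Our examples have variable curvature, and we do not decide whether hyperbolic manifolds of odd dimension have triangulations of linear size. However, the thin part of each example in (3) is a tube of constant curvature. A linear bound for hyperbolic manifolds would therefore have to use a property which these nearly hyperbolic manifolds lack. Our method says nothing about even dimensions.

The obstruction is the $\rho$-invariant of a fourfold cyclic cover. We find lens spaces $Z=T\cup W$ with large $\rho$-invariant, in which $T$ is a negatively curved tube, $W$ has bounded geometry, and both have small volume. We then replace $W$ by an almost hyperbolic manifold with the same boundary and comparable volume. This changes the $\rho$-invariant by at most a multiple of that volume.

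The use of $\rho$-invariants to bound the number of simplices is due to Cha \cite{Cha} in dimension three and to Lim and Weinberger \cite{LW} in higher dimensions. Both papers apply it to lens spaces; see also \cite{CL,Lim}. The replacement of $W$ is a form of Ontaneda's Riemannian hyperbolization \cite{Ontaneda}, which builds on the work of Charney and Davis \cite{CD} and of Gromov and Thurston \cite{GT}. Ontaneda chooses his hyperbolizing piece after the manifold is given. We need a single piece for an infinite family, so we give a different construction, which starts from a thick triangulation.\\

\noindent Throughout, $n=2k+1\ge5$. The letters $c$ and $C$ denote positive constants which may change from line to line. They depend on $n$ and on quantities which have been fixed, but never on the parameters $P$ and $a$ below or on the member of a family.\\

\noindent\textbf{Definition} (\textit{bounded geometry}). A family of Riemannian manifolds has \textit{bounded geometry} if the injectivity radius is bounded below, and the curvature tensor and each of its covariant derivatives are bounded, uniformly over the family. For manifolds with boundary we require a product collar of fixed width and impose these conditions on the doubles.\\

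We use the following Riemannian version of Breslin's theorem. The complex is constructed in \cite{BDG}, and the map and its differential are treated in \cite{DVW}.

\begin{lemma}\label{thick}
Let $M$ be a closed Riemannian $n$-manifold with $|K|\le1$, and let $0<\delta\le c\min(1,\operatorname{inj}M)$. There is a homeomorphism $\phi$ from a Euclidean simplicial complex to $M$ with the following properties. Each $n$-simplex is affinely $C$-bilipschitz to the regular simplex of edge length $\delta$. On each $n$-simplex $\phi$ is smooth and, in normal coordinates at a vertex, $d\phi$ is within $C\delta$ of a fixed linear isometry. In particular, the number of simplices is at most $C\delta^{-n}\vol(M)$.
\end{lemma}

The upper bound in the Theorem follows from an estimate for the volume of a tube, of the kind introduced in \cite{Gromov}.

\begin{lemma}\label{upper}
$\Delta_n(v)\le\exp(Cv^{4/(n-3)})$ for $v\ge1$.
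\end{lemma}

\begin{proof}
Let $\gamma$ be a shortest closed geodesic of $M$, of length $\ell$. By Lemma \ref{thick} it suffices to show that $\vol(M)\ge c(\log(1/\ell))^{(k-1)/2}$ when $\ell$ is small.

Let $\mu\le1$ be a Margulis constant and let $\hat M$ be the cover of $M$ with fundamental group $\langle\gamma\rangle$. Its $\mu$-thin part embeds in $M$. Each ray normal to $\gamma$ in $\hat M$ contains a point $x$ at which the shortest essential loop has length $\mu/2$. The ball $B(x,\mu/10)$ lies in the $\mu$-thin part and has volume at least $c$. The $r$-neighborhood of $\gamma$ has volume at most $C\ell e^{(n-1)r}$ by the Heintze--Karcher inequality. Hence $d(x,\gamma)\ge R+1$, where $R=c\log(1/\ell)$.

The normal holonomy of $\gamma$ preserves an orthogonal splitting into $k$ planes. The norms of the components of a unit normal vector define a map $f$ from $\hat M\setminus\gamma$ onto the positive orthant of $S^{k-1}$, constant on normal rays. Let $J$ be the Jacobi field of a variation through unit speed normal rays. Then $\langle J,J'\rangle(0)=0$, and $J'(0)$ is the covariant derivative of the initial vector. Since $-1\le K\le0$,
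\[
(|J|^2)''=2|J'|^2+2\langle J'',J\rangle\ge2|J'|^2+2|J''|^2 .
\]
The integral of the right side over $[0,1]$ is at least $|J'(0)|^2$, so $|J(t)|^2\ge(t-1)|J'(0)|^2$ for $t\ge1$. Thus $f$ is locally $CR^{-1/2}$-Lipschitz outside the $R$-neighborhood of $\gamma$. We can therefore choose $cR^{(k-1)/2}$ of the balls $B(x,\mu/10)$ to be disjoint.
\end{proof}

\noindent\textbf{Definition} (\textit{$\rho$-invariant}). Let $U$ be a compact oriented topological manifold of even dimension and let $\xi\in H^1(U;\Z/4)$. Let $\df(U,\xi)$ be the signature of $U$ with coefficients in the flat line bundle with holonomy $i^{\xi}$, minus the signature with coefficients in $\C$. Skew-Hermitian forms are first multiplied by $i$. This number is additive under gluing along boundary components, and it vanishes when $U$ is closed \cite[\S14B]{Wall}. If $M$ is closed, oriented and of odd dimension, there is a cobordism $(U,\xi)$ from $m$ copies of $(M,0)$ to $m$ copies of $(M,\xi)$ for some $m>0$. The $\rho$\textit{-invariant} of Atiyah and Singer \cite{AS} is $\rho(M,\xi)=\df(U,\xi)/m$. It is a topological invariant, and for every $U$ we have
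\begin{equation}\label{defect}
\rho(\partial U,\xi)=\df(U,\xi).
\end{equation}

The next lemma is a variant of the bounds in \cite{Cha,LW,CL}. We include a proof which covers all odd dimensions and all triangulations.

\begin{lemma}\label{rho}
If $M$ is a closed oriented $n$-manifold and $\xi\in H^1(M;\Z/4)$, then $|\rho(M,\xi)|\le C\Delta(M)$.
\end{lemma}

\begin{proof}
Let $G=\Z/4$, let $B$ be the quotient by $G$ of the join of $n+1$ copies of $G$, and let $\iota:B\to BG$ classify this cover. Barycentrically subdivide a minimal triangulation of $M$. In the $G$-cover defined by $\xi$, send the barycenters of the $j$-simplices equivariantly to the $j$-th copy of $G$. This gives a map $\varphi:M\to B$ which takes each simplex isomorphically to a simplex, and $\iota\varphi$ classifies $\xi$.

The group of stable maps from $B_+$ to $BG$ is finite, because $B$ is a finite complex and the reduced homology groups of $BG$ are finite. Hence there are $s,m>0$, depending only on $n$, and a based homotopy
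\[
B_+\wedge S^s\times[0,1]\longrightarrow BG_+\wedge S^s
\]
from $\mathrm{const}_+\wedge f_m$ to $\iota_+\wedge f_m$. Here $f_m$ is a PL map of degree $m$ for which a generic point has exactly $m$ preimages. Projection to $S^s$ gives a map $f:B\times S^s\times[0,1]\to S^s$. The open set where $f$ avoids the base point maps to $BG$, by the constant map at time $0$ and by $\iota$ at time $1$.

Approximate $f$ relative to the ends by a map $f'$ which is simplicial for a subdivision of the product cell structure. Choose a generic point $y$ far from the base point, and let $U$ be its preimage in $M\times S^s\times[0,1]$ under $f'\circ(\varphi\times\mathrm{id})$. The subdivision pulls back under $\varphi\times\mathrm{id}$, so $U$ has at most $C\Delta(M)$ cells. It maps to $BG$, and its ends are $m$ copies of $(M,0)$ and $m$ copies of $(M,\xi)$.

The preimage of the open simplex containing $y$ is homeomorphic to $U\times\R^s$, which is therefore an oriented manifold. So $U\times\C P^{2s}$ is a compact oriented manifold, and its Betti numbers with any rank one coefficients are at most $C\Delta(M)$. By \eqref{defect}, $|\rho(M\times\C P^{2s},\xi)|\le C\Delta(M)$. Multiplying by $\C P^{2s}$ does not change signatures, so it does not change $\rho$.
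\end{proof}

Next we choose the rotation angles of the tube. Let $P$ be a large power of $2$, and let $\|x\|$ be the distance from $x$ to $\Z$. Put
\[
\kappa=\tfrac15\quad\text{if }k=2,\qquad\kappa=c(\log P)^{1-k}\quad\text{if }k\ge3 .
\]

\begin{lemma}\label{angles}
There is $\theta\in\R^k$ such that each $P\theta_j$ is an odd integer, $|\theta_j|\le C\kappa^{-1}P^{-1/k}$, and
\begin{equation}\label{good}
\prod_{j=1}^k\|m\theta_j\|\ge\frac{\kappa}{P}\qquad\text{whenever }P\nmid m .
\end{equation}
\end{lemma}

\begin{proof}
We first ignore the bound on $|\theta_j|$. Niederreiter \cite{Nied} proved that for some odd $b$ all partial quotients of $b/P$ are at most $3$. Then $m\|mb/P\|\ge1/5$ for $0<m<P$, so $(1/P,b/P)$ satisfies \eqref{good} for $k=2$.

For $k\ge3$ we use the averaging argument of Korobov and Hlawka. Choose the odd residues $P\theta_j$ independently at random. If $P\nmid m$, then $\|m\theta_j\|\ge1/P$, and $\|m\theta_j\|\le t$ with probability at most $4t$. Dividing the first $k-1$ factors into dyadic ranges, we find that \eqref{good} fails for this $m$ with probability at most $C\kappa(\log P)^{k-1}/P$. This is less than $1/P$ if the constant in $\kappa$ is small, so some choice works for all $m$.

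The lattice $\Lambda=\Z^k+\Z\theta$ has covolume $1/P$, and its nonzero vectors have length at least $(\kappa/P)^{1/k}$. By Minkowski's second theorem it has a basis of vectors of length at most $C\kappa^{-1}P^{-1/k}$. Since $\Lambda/\Z^k$ is a cyclic $2$-group, one of these vectors generates it. Replace $\theta$ by that vector.
\end{proof}

Let $Z$ be the quotient of $S^n\subset\C^{k+1}$ by the group generated by the rotation with angles $2\pi(\theta_1,\dots,\theta_k,1/P)$. Let $\xi\in H^1(Z;\Z/4)$ take the value $1$ on this generator.

\begin{lemma}\label{lens}
For large $P$ we have $|\rho(Z,\xi)|\ge c\kappa^kP$.
\end{lemma}

\begin{proof}
The $G$-signature theorem (see \cite[\S7]{AS}, \cite[\S14E]{Wall}) gives
\[
|\rho(Z,\xi)|=\Bigl|\sum_{0<|m|<P/2}\frac{i^m-1}{P}\cot\frac{\pi m}{P}\prod_{j=1}^k\cot(\pi m\theta_j)\Bigr| .
\]
Let $m_0=1/(2\max|\theta_j|)\ge c\kappa P^{1/k}$. Multiply the terms with $|m|\le m_0$ by $\prod\theta_j$. They are then bounded by $2|\pi m|^{-k-1}$, and as $P\to\infty$ their sum converges to
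\[
\pi^{-k-1}\sum_{m\ne0}\frac{i^m-1}{m^{k+1}} .
\]
This series is negative for odd $k$, and equals $2i(1-3^{-k-1}+5^{-k-1}-\cdots)$ for even $k$. So these terms have a sum of absolute value at least $c\prod|\theta_j|^{-1}\ge c\kappa^kP$.

By \eqref{good}, a box of volume less than $\kappa/P$ with sides parallel to the axes contains at most one of the points $m\theta$ modulo $\Z^k$. A box of volume $w\ge\kappa/P$ therefore contains at most $2wP/\kappa$ of them. Dividing each $\|m\theta_j\|$ into dyadic ranges gives
\[
\sum_{m=1}^{P-1}\prod_j\|m\theta_j\|^{-1}\le C\kappa^{-1}P(\log P)^k .
\]
For $|m|>m_0$ we have $P^{-1}|\cot(\pi m/P)|\le1/m_0$. The remaining terms thus contribute at most $C\kappa^{-2}P^{1-1/k}(\log P)^k$, which is $o(\kappa^kP)$.
\end{proof}

We now cut $Z$ into two pieces whose volumes are much smaller than its $\rho$-invariant. For $0<a\le1$ let
\[
V=\kappa^{-1}(\log P)^{k-1}(P/\kappa)^{a(k-1)/k}.
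\]

\begin{lemma}\label{tube}
We can write $Z=T\cup W$, where $T\cong D^{2k}\times S^1$ and $Y=T\cap W$ is the common boundary, so that the following hold uniformly in $a$ and $P$.
\begin{enumerate}
\item $W$ has a metric of bounded geometry and volume at most $CV$. Let $g_Y$ be its restriction to $Y$.
\item Let $\epsilon>0$ and let $L$ be sufficiently large. Then $T$ has a metric of volume at most $C(L)V$ which equals $dr^2+e^{2r}g_Y$ on a collar $[L-1,L]\times Y$, with boundary $r=L$. Its curvature lies in $[-C,-ca^2]$, and within $\epsilon$ of $-1$ if $a=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $O$ be a right-angled orthant in the $k$-dimensional hyperbolic space of curvature $-a^2$. Let $d_1,\dots,d_k$ be the distances to its walls and let $d_0$ be the distance to its corner. Consider the metric
\[
g=g_O+\cosh^2(ad_0)\,dt^2+\sum_{j=1}^k\sinh^2(d_j)\,d\vartheta_j^2
\]
on $\C^k\times\R$, where $(d_j,\vartheta_j)$ are polar coordinates on the $j$-th factor. For $a=1$ this is $\h^n$. In general it is obtained from the metric of constant curvature $-a^2$ by adding the smooth tensors $(\sinh^2d_j-a^{-2}\sinh^2(ad_j))\,d\vartheta_j^2$.

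The first two terms of $g$ describe an intersection of $k$ orthogonal half-spaces of curvature $-a^2$, and $g$ is a warped product over it. On this base,
\begin{gather*}
\nabla^2d_j=a\tanh(ad_j)\,(g-dd_j^2),\\
\langle\nabla d_i,\nabla d_j\rangle=\tanh(ad_i)\tanh(ad_j)\quad(i\ne j).
\end{gather*}
Put $\mu_j=\tanh(ad_j)/\tanh(d_j)\in[a,1]$. By the warped product formulas, the sectional curvatures are convex combinations of the numbers $-a^2$, $-1$, $-a\mu_j$ and $-\mu_i\mu_j$. So $-1\le K\le-a^2$, and $g$ is a Hadamard metric.

These metrics have bounded geometry uniformly in $a$. Indeed, the $j$-th added tensor has bounded derivatives where $d_j\le2$, and $\log\sinh d_j$ has bounded derivatives of positive order on the base where $d_j\ge1$. In the same way, $\log\cosh(ad_0)$ and
\[
F=\sum_{j=1}^k\log\cosh d_j
\]
have bounded derivatives of positive order. The function $F$ is convex, since each $d_j$ is the distance to a totally geodesic subspace. Also $|\nabla F|\ge\max_j\tanh d_j$, which is at least $1/2$ where $F\ge k$.

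Let $F_0=\log(P/\kappa)$ and $\ell=e^{-aF_0/k}/P$. Let $\gamma$ be the isometry which adds $\ell$ to $t$ and $2\pi\theta_j$ to $\vartheta_j$, and put $T_0=\{F\le F_0\}/\langle\gamma\rangle$. In the hyperboloid model one sees that $\cosh(ad_0)\,d\!\vol_O=\prod_j\cosh(ad_j)\,dd_j$. With $v_j=\log\cosh d_j\ge0$ this gives
\[
\vol(T_0)\le C\ell\int_{\sum v_j\le F_0}e^{(1+a)\sum v_j}\,dv\le C\ell F_0^{k-1}e^{(1+a)F_0}\le CV .
\]

The sphere $\Sigma=\{F=F_0,\ t=0\}$ has bounded geometry, and the rotation part of $\gamma$ generates an action of $\Z/P$ on it. Suppose $P\nmid m$. At each point of $\Sigma$, \eqref{good} gives $\prod_j\|m\theta_j\|\cosh d_j\ge1$, so $\|m\theta_j\|\cosh d_j\ge1$ for some $j$. The map $(d_j,\vartheta_j)$ to $\h^2$ is $1$-Lipschitz, so the $m$-th power of the rotation moves this point a distance at least $1$.

Let $\lambda=P\ell\cosh(ad_0)$. On $\Sigma$ we have $d_0\ge\max_jd_j\ge F_0/k$, so $\lambda\ge1/2$. Define
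\[
W=\{(z,w)\in\Sigma\times\h^2:\ \sinh d(0,w)\le\lambda(z)\}\big/(\Z/P),
\]
where the generator rotates $\h^2$ by $2\pi/P$. Identify $\partial W$ with $\partial T_0$ by letting the angle $\vartheta$ in $\h^2$ be $2\pi t/(P\ell)$. Then $T_0\cup W$ is the quotient of $(D^{2k}\times S^1)\cup(S^{2k-1}\times D^2)$ by $\Z/P$, which is $Z$. The two boundary metrics are
\[
g_\Sigma+(\lambda/2\pi)^2d\vartheta^2\qquad\text{and}\qquad g_\Sigma+d(\operatorname{arcsinh}\lambda)^2+\lambda^2d\vartheta^2 .
\]
They are uniformly equivalent, with bounds on all derivatives. By the displacement estimate, $(\Sigma\times\h^2)/(\Z/P)$ has bounded geometry, and $\partial W$ is the graph of a function with bounded derivatives. So we can make the metric of $W$ a product near $\partial W$ and retain bounded geometry. The disk over $z$ has area at most $2\pi\lambda(z)$, so $\vol(W)\le C\vol(\partial T_0)\le C\vol(T_0)$. This proves (1).

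For (2), recall that the curvature of $\psi^{-2}g$ on the plane spanned by $g$-orthonormal vectors $e_1,e_2$ is
\begin{equation}\label{conf}
\psi^2K+\psi\bigl(\nabla^2\psi(e_1,e_1)+\nabla^2\psi(e_2,e_2)\bigr)-|\nabla\psi|^2 .
\end{equation}
We first find a complete metric on the open tube with an end of the form $x^{-2}\bar g$, $0<x\le1/2$, where $\bar g$ is uniformly equivalent to $dx^2+g_Y$ with bounds on all derivatives.

If $a=1$, take $\h^n/\langle\gamma\rangle$ and $x=e^{-d(\cdot,T_0)}$. If $\mathcal S\ge0$ is the shape operator of $\partial T_0$, then
\[
\bar g=dx^2+\tfrac14\,g\bigl((1+x^2+(1-x^2)\mathcal S)^2\,\cdot\,,\cdot\bigr)\big|_{\partial T_0}.
\]
If $a<1$, let $x=F_0-F$ and take $\psi(x)^{-2}g$ on the interior of $T_0$. Here $\psi$ is a fixed smooth concave function, equal to $x$ for $x\le1/2$ and constant for $x\ge1$. Since $\psi(x)$ is concave on $T_0$, \eqref{conf} shows that the curvature lies in $[-C,-a^2/4]$.

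Put $r=-\log x$ and replace $\bar g$ by $\bar g+\zeta\,(dx^2+g_Y-\bar g)$. The cutoff $\zeta$ rises from $0$ to $1$ on $L/3\le r\le L/2$, and its first two $r$-derivatives are $O(1/L)$. By \eqref{conf}, the curvature on $r\ge L/3$ is now $-|dx|^2+O(1/L)$, with the norm taken in the new $\bar g$. This norm is bounded above and below, and equals $1$ if $a=1$. Let $T$ be the part where $r\le L$.
\end{proof}

The next five lemmas show how to replace $W$ by an almost hyperbolic manifold. Fix a family of compact oriented Riemannian $n$-manifolds $W$ of bounded geometry, each with nonempty connected boundary $(Y,g_Y)$. We begin with a polyhedral approximation.

\begin{lemma}\label{poly}
Let $\eta>0$. There are a number $D\ge1$ and a compact set of nondegenerate Euclidean simplices such that each $W\cup\operatorname{Cone}(Y)$ is homeomorphic to a complex $A$ made of at most $C\vol(W)$ of these simplices, with the following property. The space of directions at the cone point $o$ is $(1+\eta)$-bilipschitz to $(Y,D^{-2}g_Y)$. At every other point it is $(1+\eta)$-bilipschitz to the unit sphere.
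\end{lemma}

\begin{proof}
Apply Lemma \ref{thick}, after a fixed rescaling, to the double of $W$, with $\delta$ small. Let $t$ be the signed distance from $Y$, negative on $W$. Choose a function $\bar t$, affine on simplices, with $|\bar t-t\phi|\le\delta^2$ and $|\bar t|\ge\delta^2$ at each vertex. In the product collar, $\bar t\phi^{-1}-t$ is $O(\delta)$-Lipschitz. So the zero set of $\bar t\phi^{-1}$ is the graph of an $O(\delta)$-Lipschitz function on $Y$, and $A_0=\{\bar t\le0\}$ is homeomorphic to $W$. The cells of $A_0$ lie in a compact set of nondegenerate convex polytopes depending on $\delta$. Subdivide them barycentrically, and join each boundary simplex to a new vertex $o$ by edges of length $D$.

As $D\to\infty$, the space of directions at $o$, scaled by $D$, becomes $(1+o(1))$-bilipschitz to $\partial A_0$. Extend $\phi$ over the cone near $\partial A_0$ by sending the segments toward $o$ to lines in the $t$-direction. The result is a local homeomorphism which is smooth on each simplex, with differential within $O(\delta)+o(1)$ of an isometry. Its differential gives the required map of directions at each point of $A_0$. The tangent cones at the remaining points other than $o$ are, up to distortion $1+o(1)$, products of $\R$ with tangent cones of $\partial A_0$. Take $\delta$ small and then $D$ large.
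\end{proof}

The following pieces are those of Charney and Davis \cite[\S6]{CD}, made large as in \cite{Ontaneda}. We recall the construction in order to have the precise statement that we need.

\begin{lemma}\label{piece}
For every $R$ there is a compact oriented hyperbolic $n$-manifold $X$ with corners, with an isometric action of the symmetry group of the $n$-cube, such that:
\begin{enumerate}
\item The faces of $X$, which may be disconnected, correspond equivariantly to the faces of the cube. Each vertex is a single point.
\item A symmetry which fixes a face of the cube pointwise also fixes the corresponding face of $X$ pointwise. It preserves the orientation of $X$ exactly when it preserves that of the cube.
\item Each $R$-ball in $X$ is isometric to a ball in an intersection of half-spaces of $\h^n$ with mutually orthogonal boundaries. These correspond to distinct facets of the cube, no two of them opposite.
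\end{enumerate}
\end{lemma}

\begin{proof}
The form $-(1+\sqrt2)x_0^2+x_1^2+\dots+x_n^2$ is unimodular over $\Z[\sqrt2]$, and its Galois conjugate is positive definite. Let $\Gamma$ be the group of its integral isometries which are congruent to $1$ modulo $N$. For all multiples $N$ of a suitable integer, $\Gamma$ is a torsion-free cocompact lattice in the identity component of $O(n,1)$; see \cite{MR} and \cite[\S6]{CD}. We can choose $N$ so that $\h^n/\Gamma$ has arbitrarily large injectivity radius.

For $\gamma,\gamma'\in\Gamma$ and $i,j\ge1$, the number $\langle\gamma e_i,\gamma'e_j\rangle-\delta_{ij}$ is divisible by $N$, and its conjugate has absolute value at most $2$. So it is zero or has absolute value at least $N^2/2$. If it is zero and $i=j$, definiteness of the conjugate form gives $\gamma e_i=\gamma'e_i$. Thus two of the cooriented hyperplanes $(\gamma e_i)^\perp$ are equal, or orthogonal with different indices, or far apart. Cut $\h^n/\Gamma$ along their images to obtain $X$, and label its facets by index and side. This gives (3) for large $N$.

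The signed permutations of $e_1,\dots,e_n$ normalize $\Gamma$ and act on $X$. Let $(\gamma_ie_i)_{i\in I}$ be orthonormal. A signed permutation of these vectors, extended by the identity on their orthogonal complement, is integral and congruent to the same signed permutation of the $e_i$. The two therefore act identically on $\h^n/\Gamma$, which gives (2). If $|I|=n$, the vectors $\gamma_ie_i$ and their normalized cross product are the columns of an element of $\Gamma$. So there is only one $n$-fold intersection point, which gives (1).
\end{proof}

Gluing these pieces produces singularities, because their angles are right angles. We will remove the singularities by slowly changing the angles to those of $A$. Here is the deformation of a single corner.\\

\noindent\textbf{Definition} (\textit{quotient form}). If $q$ is a positive definite quadratic form on $\R^I$ and $J\subset I$, the \textit{quotient form} on $\R^J$ is $[q]_J(v)=\min\{q(w):w_J=v\}$, where $w_J$ denotes the coordinate projection. We also regard it as a form on $\R^I$. For $i\in J$, taking this quotient commutes with restriction to $u_i=0$.

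\begin{lemma}\label{corner}
Fix $C_0$ and let $L$ be large. To each form $h$ on $\R^I$ with $|I|\le n$ and $|u|^2\le h(u)\le C_0|u|^2$ we can assign a smooth function $\Phi$, a vector field $E$, and Riemannian metrics $q$ and $g$ on the orthant $\R_+^I$. The assignment respects relabeling of coordinates, $|u|^2\le\Phi\le C|u|^2$, the metric $q$ is uniformly equivalent to $|du|^2$, and the following hold.
\begin{enumerate}
\item The restrictions of $\Phi,E,q,g$ to a face $u_i=0$ depend only on the restriction of $h$.
\item Where $u_j\ge e^{(n+5)L}$, $\Phi$ and $g$ are obtained by adding $u_j^2$ and $du_j^2$ to those assigned to $[h]_{I\setminus\{j\}}$.
\item Where $|u|\le e^{3L}$, we have $\Phi=h(u)$ and $g=h$.
\item $(1+u_i)\,\partial_iq=O(1/L)$. If $u_j\le e^L$ for all $j\in J$, then $[q]_J=[h]_J$.
\item $E\Phi=2\Phi$ and $g(E,\cdot)=d\Phi/2$.
\item $g=q+O(1/L)$ and $du_i(E)=(1+O(1/L))u_i$. The Jacobian matrix of $E$ is $\mathrm{Id}+O(1/L)$.
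\end{enumerate}
\end{lemma}

\begin{proof}
A superscript $J$ will denote the object assigned to $[h]_J$, evaluated at $u_J$. We say that an object \textit{splits above $s$} if, wherever $u_j\ge e^s$, it is the sum of the object assigned to $[h]_{I\setminus\{j\}}$ and the standard one in $u_j$, namely $u_j^2$, $u_j\partial_j$ or $du_j^2$.

Let $\chi:\R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. The functions
\[
\chi_J^{s,w}(u)=\prod_{j\in J}\chi\Bigl(\frac{\log u_j-s}{w}\Bigr)\prod_{j\in I\setminus J}\Bigl(1-\chi\Bigl(\frac{\log u_j-s}{w}\Bigr)\Bigr),\qquad J\subset I,
\]
form a partition of unity. Write $\chi^s_J=\chi_J^{s,1}$. On the face $u_i=0$ only sets $J$ containing $i$ contribute, so (1) will be visible in each formula below.

\textit{The function $\Phi$.} Let $s_0=(n+3)L$ and $s_1=s_0+L$. Define
\[
q_0=\frac1L\int_{s_0}^{s_1}\sum_J\chi_J^s\,\bigl([h]_J+|du_{I\setminus J}|^2\bigr)\,ds,\qquad\Phi(u)=q_0(u,u).
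\]
Both split above $s_1+1$, and $q_0=h$ if all $u_j\le e^{s_0}$. The derivative $\partial_i\chi^s_J$ is $O(1/u_i)$. It vanishes unless $\log u_i-1\le s\le\log u_i$ and $|u_J|\le Cu_i$. Hence $(1+u_i)\partial_iq_0=O(1/L)$. We also have
\[
\Phi=|u|^2+\frac1L\int_{s_0}^{s_1}\Theta_s\,ds,\qquad\text{where }\Theta_s=\sum_J\chi_J^s\,\bigl([h]_J(u_J)-|u_J|^2\bigr).
\]
When we differentiate this in $u_i$, the terms containing $\partial_i\chi^s_J$ contribute $O(u_i/L)$. Thus
\begin{equation}\label{gauss0}
d\Phi/2=q_0(u,\cdot)+O(|u|/L).
\end{equation}

\textit{The field $E$.} Since $\Theta_s(u)=e^{2s}\Theta_0(e^{-s}u)$, we have $d\Theta_s(u)-2\Theta_s=-\partial_s\Theta_s$, where $u$ also denotes the radial vector field. Therefore
\[
d\Phi(u)=2\Phi+(\Theta_{s_0}-\Theta_{s_1})/L .
\]
Now $|\Theta_s|\le C|u|^2$ and $|d\Theta_s|\le C|u|$. So $\lambda=2\Phi/d\Phi(u)$ satisfies $\lambda=1+O(1/L)$ and $|u||d\lambda|=O(1/L)$, and it equals $1$ near the origin. Put
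\[
E=u+\sum_J\chi_J^{s_1+1}\,(\lambda^J-1)\,u_J .
\]
On the support of $\chi_J^{s_1+1}$ we have $\Phi=\Phi^J+|u_{I\setminus J}|^2$. It follows that $E\Phi=2\Phi$. The estimates for $E$ in (6) hold because $|u_J||d\chi_J^{s}|\le C$. The field $E$ splits above $s_1+2$.

\textit{The metric $q$.} Start with $q=q_0$. For $m=n+1,n,\dots,1$ in turn, replace $q$ by
\[
\sum_J\chi_J^{mL,L}\,\bigl(q-[q]_J+[h]_J\bigr).
\]
Each form in parentheses is uniformly positive definite and has quotient $[h]_J$. The derivative bound in (4) and the splitting above $s_1+1$ are preserved.

At a given point, one of the $n+1$ intervals $(mL,(m+1)L)$ contains none of the numbers $\log u_j$. At that step only $J'=\{j:u_j\le e^{mL}\}$ contributes, and afterwards $[q]_{J'}=[h]_{J'}$. The later steps involve only subsets of $J'$, so they change nothing. This proves (4).

The difference $q-q_0$ is bounded and involves only those $du_j$ for which $u_j\le e^{(n+2)L}$. It vanishes wherever $q_0=h$, and so vanishes unless $|u|\ge e^{(n+3)L}$. Hence $(q-q_0)(u,\cdot)=O(e^{-L}|u|)$, and \eqref{gauss0} gives
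\begin{equation}\label{gauss}
d\Phi/2=q(E,\cdot)+O(|u|/L).
\end{equation}

\textit{The metric $g$.} Let $\nu=\sqrt\Phi$, so that $d\nu(E)=\nu$, and define
\[
g_0(v)=d\nu(v)^2+q\bigl(v-d\nu(v)E/\nu\bigr).
\]
This equals $h$ near the origin and satisfies $g_0(E,\cdot)=d\Phi/2$. By \eqref{gauss}, $g_0=q+O(1/L)$. Finally put
\[
g=\sum_J\chi_J^{s_1+2}\,\bigl(g_0^J+|du_{I\setminus J}|^2\bigr).
\]
On the support of $\chi_J^{s_1+2}$, the coordinates outside $J$ split off from $\Phi$, $E$ and $q$. So each form in parentheses satisfies the conditions on $g$ in (5) and (6), and hence so does $g$. It splits above $s_1+3$, which gives (2). Where all $u_j\le e^{s_0}$ we have $q=h$, $E=u$ and $g=h$, which gives (3).
\end{proof}

\noindent\textbf{Definition} (\textit{$\eta$-chart}). An $\eta$\textit{-chart} at a point $z$ of a length space is a $(1+\eta)$-bilipschitz open embedding of the ball $B(100)\subset\h^n$ which takes the center to $z$. It is \textit{smooth} if it is a diffeomorphism onto a Riemannian open set and the pulled back metric is $\eta$-close to the hyperbolic metric in $C^{10}$.\\

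We can now assemble the deformed corners into a space which is almost hyperbolic away from one point.

\begin{lemma}\label{hyp}
Fix $\eta$ and the complexes $A$ of Lemma \ref{poly}, and let $L$ be sufficiently large. For each $A$ there is a compact piecewise Riemannian space $S$ of volume at most $C(L)\vol(W)$, with a point $o$, such that:
\begin{enumerate}
\item On $B(o,2L)$ the metric is $dr^2+\sinh^2(r)\,g_o$, where $g_o$ is the metric on the space of directions of $A$ at its cone point.
\item There is a $2\eta$-chart at every point outside $B(o,L)$.
\item $S\setminus\{o\}$ is an oriented manifold. It has a map to $W$ whose restriction to a small sphere about $o$ is homotopic to the inclusion of $Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
In each $n$-simplex of $A$, with barycentric coordinates $\beta_w$, the set $\{0\le\beta_w\le\beta_v\text{ for all }w\}$ is a convex polytope for each vertex $v$. The ratios $\beta_w/\beta_v$ identify it with a cube, and these cubes subdivide $A$. Their facets are defined by the affine functions $\beta_w$ and $\beta_v-\beta_w$. When two cubes share a facet, the functions which define the adjacent facets agree on it.

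Let $\sigma$ be a face of dimension $d$. In a cube containing it, $\sigma$ is the intersection of a set $I$ of facets. The differentials of their defining functions identify the normal cone of $\sigma$ in this cube with $\R_+^I$, and its Euclidean metric with a form $h$. These orthants are glued along coordinate faces to form the full normal cone $N_\sigma$, and the forms $h$ agree on common faces. The face corresponding to $J\subset I$ has the form $[h]_J$. After a fixed rescaling of $A$, all these forms satisfy the hypothesis of Lemma \ref{corner}. By part (1) of that lemma, $\Phi$, $E$, $q$ and $g$ are defined on $N_\sigma$.

Let $S_\sigma$ be the hypersurface $-\langle x,x\rangle=1+\Phi(u)$ in $\R^{d,1}\times N_\sigma$, with $x$ future pointing. Give it the metric induced by $\langle dx,dx\rangle+g$. Write $\nu=\sqrt\Phi=\sinh r$ and $x=p\cosh r$, with $p\in\h^d$. The metric becomes
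\begin{equation}\label{model}
dr^2+\cosh^2(r)\,g_{\h^d}+(g-d\nu^2).
\end{equation}
By Lemma \ref{corner}(5), the last term is nonnegative with kernel spanned by $E$. So the metric is positive definite.

Let $\h_\sigma$ be the space defined in the same way with $h$ in place of both $\Phi$ and $g$. It is the hyperbolic cone over the space of directions of $A$ at an interior point of $\sigma$. It is therefore $(1+\eta)$-bilipschitz to $\h^n$ unless $\sigma=o$.

\textit{Construction of $S$.} Take $X$ from Lemma \ref{piece}, with $R$ large in terms of $L$. Replace each cube of $A$ by a copy of $X$, and glue the copies by the symmetries which glue the cubes. Call the result $Q$. By Lemma \ref{piece}, each $R$-ball in $Q$ is isometric to a ball in the right-angled model $-\langle x,x\rangle=1+|u|^2$ in some $\R^{d,1}\times N_\sigma$.

Give $Q\times(0,\infty)$ the Lorentzian cone metric $y^2g_Q-dy^2$. Locally this is $\langle dx,dx\rangle+|du|^2$, with $y^2=-\langle x,x\rangle-|u|^2$. Here $u_i$ is $y$ times the hyperbolic sine of the distance to the $i$-th facet. Define
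\[
S=\{y^2=1+\Phi(u)-|u|^2\}\subset Q\times[1,\infty),
\]
with the metric induced by the cone metric plus $g-|du|^2$. By Lemma \ref{corner}(2), both $\Phi-|u|^2$ and $g-|du|^2$ are unchanged if a distant facet is added to or removed from $I$. So $S$ and its metric are well defined, and $S$ is locally one of the spaces $S_\sigma$.

At any point we may use only those coordinates $u_i$ which are at most $2e^{(n+5)L}$. It follows that $y$ is bounded on $S$, and that the projection $S\to Q$ is Lipschitz, with constants independent of $R$. We choose $R$ so large that each ball of radius $1000+2L$ in $S$ is a ball in some $S_\sigma$. The part of $S$ over each copy of $X$ has volume at most $C(L)$. The cone point of $A$ gives exactly one point $o$ of $S$, and (1) follows from Lemma \ref{corner}(3).

The manifold $Q\setminus\{o\}$ is oriented and $S$ is two-sided in $Q\times(0,\infty)$, so $S\setminus\{o\}$ is oriented. If $f_i^\pm$ are the distances to opposite facets of $X$, truncated at $1$, the functions $f_i^-/(f_i^-+f_i^+)$ define an equivariant map from $X$ to the cube which preserves open faces. This gives maps $S\setminus\{o\}\to Q\setminus\{o\}\to A\setminus\{o\}\simeq W$. Each cell of a small sphere about $o$ is sent into the corresponding face minus $o$, which is contractible. This proves (3).

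\textit{Charts.} Suppose that (2) fails along a sequence with $L\to\infty$, at points $(p,u^0)\in S_\sigma$. Pass to a subsequence along which the coordinates of $u^0$ in a set $J\subset I$ stay bounded and the others tend to infinity. If $J=I$, then $\sigma\ne o$. By Lemma \ref{corner}(3), arbitrarily large balls about the points are isometric to balls in $\h_\sigma$, which is a contradiction.

So $J\ne I$. The face $\tau$ corresponding to $J$ has positive dimension, and bounded neighborhoods of $u^0$ in $N_\sigma$ lie in $\R_+^{I\setminus J}\times N_\tau$. Let $u^1$ be obtained from $u^0$ by setting the coordinates in $J$ equal to zero. By Lemma \ref{corner}(4) and (6), on bounded neighborhoods $g=q_1+o(1)$, where $q_1=q|_{u^1}$ is constant on each orthant. The forms $q_1$ agree on common faces and have quotients $[h]_J$. Completing the square in each orthant gives an isometry from this constant metric to the orthogonal product of $(\R^{I\setminus J},q_1)$ and $N_\tau$ with its original metric.

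By Lemma \ref{corner}(5) and (6), $d\nu=q_1(e,\cdot)+o(1)$, where $e\in\R^{I\setminus J}$ is the $q_1$-unit vector in the direction of $u^1$. Near $u^0$, the level set $\Sigma=\{\nu=\nu(u^0)\}$ is therefore a graph of slope $o(1)$ over $e^\perp\times N_\tau$.

Let $\phi_t$ be the flow of $E$. It multiplies $\nu$ by $e^t$. For bounded $t$ it multiplies each $u_i$ by $e^{t+o(1)}$, so it changes the coefficients of $q$ by $o(1)$. Its differential is $e^t\mathrm{Id}+o(1)$. Use $(t,w)\mapsto\phi_t(w)$, $w\in\Sigma$, as coordinates. Since $E$ spans the kernel of $g-d\nu^2$ and $\nu(u^0)\to\infty$, the metric \eqref{model} is
\[
(1+o(1))\Bigl(dt^2+e^{2t}\bigl(\nu(u^0)^2g_{\h^d}+g|_\Sigma\bigr)\Bigr).
\]
On bounded sets the inner metric is $(1+o(1))$-bilipschitz to $\R^{\dim\tau-1}\times N_\tau$. With this product in its place, the formula is the metric of $\h_\tau$ in horospherical coordinates. So there are $2\eta$-charts at our points, which is again a contradiction.
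\end{proof}

A space with such charts can be smoothed. This is an argument of Reifenberg type; compare \cite[Appendix 1]{CC}. The zero set construction in the proof is adapted from \cite{FMN}.

\begin{lemma}\label{smooth}
For each $\epsilon>0$ there is $\eta>0$ with the following property. Let $S$ be a compact oriented piecewise Riemannian $n$-manifold which is Riemannian, with $|K+1|\le\epsilon$, within distance $1000$ of $\partial S$. Suppose that there is an $\eta$-chart at each point $z$ with $d(z,\partial S)\ge200$, and a smooth one if also $d(z,\partial S)\le500$.

Then there is a compact oriented Riemannian manifold $H$ with $|K+1|\le\epsilon$ and $\vol(H)\le C\vol(S)$. It agrees with $S$ within distance $300$ of the boundary and has injectivity radius at least $1$ elsewhere. Every class in $H^1(\partial S;\Z/4)$ which extends over $S$ extends over $H$.
\end{lemma}

\begin{proof}
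Choose a maximal $1$-separated set of points $z_\alpha$ at distance at least $200$ from $\partial S$, and oriented charts $\phi_\alpha$ at them, smooth where possible. Use normal coordinates on $B(100)$. Let $b$ be a bump function equal to $1$ on $B(2)$ and supported in $B(3)$. Define $\Psi:S\to\prod_\alpha\R^{n+1}$ by letting its $\alpha$-component at $\phi_\alpha(x)$ be $b(x)(1,x)$, extended by zero. We work over the points at distance more than $250$ from $\partial S$. ``Close'' will mean that the error tends to zero with $\eta$.

By the Arzel\`a--Ascoli theorem, if $d(z_\alpha,z_\beta)\le20$, then $\phi_\beta^{-1}\phi_\alpha$ is uniformly close on $B(10)$ to an orientation-preserving isometry. It is $C^8$-close if both charts are smooth. If $d(z_\alpha,\partial S)\le450$, let $\Psi_\alpha=\Psi\phi_\alpha$ on $B(10)$, and let $g_\alpha$ be the pulled back metric. Otherwise obtain $\Psi_\alpha$ from $\Psi\phi_\alpha$ by replacing each transition map by the nearby isometry, and let $g_\alpha$ be the hyperbolic metric.

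Each $\Psi_\alpha$ has boundedly many nonzero components and is bounded in $C^8$. It is uniformly bilipschitz, because near every point some component is $(1,x)$. So its image has a tubular neighborhood of uniform radius. Let $\pi_\alpha$ be the nearest point projection, and let $\Pi_\alpha(y)$ be the orthogonal projection onto the normal space at $\pi_\alpha(y)$. On overlaps, the maps $\Psi_\alpha$ are uniformly close after composition with the isometries, and hence $C^7$-close. So the $\pi_\alpha$ are $C^5$-close to one another, as are the $\Pi_\alpha$.

On a small uniform neighborhood of the image of $\Psi$, cutoff functions of the first coordinates of the components give a partition of unity $\omega_\alpha$ with bounded derivatives. Let $\pi=\sum\omega_\alpha\pi_\alpha$. Let $\Pi$ be the spectral projection of $\sum\omega_\alpha\Pi_\alpha$ for its eigenvalues near $1$, and consider the equation
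\[
\Pi(y)\bigl(y-\pi(y)\bigr)=0 .
\]
Near the image of $\Psi_\alpha$, applying $\Pi_\alpha(y)$ gives an equivalent equation, whose left side is $C^5$-close to $y-\pi_\alpha(y)$. By the implicit function theorem, the solution set is a $C^4$-small normal graph over that image. Thus it is an oriented manifold. Give it the metric $\sum\omega_\alpha(\Psi_\alpha^{-1}\pi_\alpha)^*g_\alpha$, which is $C^2$-close to the hyperbolic metric in each graph chart. This gives the bounds on curvature, injectivity radius and volume.

Over the points at distance less than $400$ from $\partial S$, all the $\pi_\alpha$ coincide, and the solution set is $\Psi(S)$ with the metric of $S$. Attach the rest of the collar to obtain $H$. Finally, a class in $H^1(S;\Z/4)$ is given on the contractible sets $\phi_\alpha(B(5))$ by transition functions which are constant on the overlaps of the sets $\phi_\alpha(B(3/2))$. The same constants define a class on $H$ which agrees with the original one on the collar.
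\end{proof}

Together these lemmas give a relative Riemannian hyperbolization with a linear bound on volume.

\begin{lemma}\label{cap}
Let $\epsilon>0$ and let $L$ be sufficiently large. For each $W$ in the family there is a compact connected oriented Riemannian manifold $H$ with $\partial H=\partial W=Y$ such that:
\begin{enumerate}
\item $|K+1|\le\epsilon$, and the metric is $dr^2+e^{2r}g_Y$ on a collar $[L,L+1]\times Y$, with boundary $r=L$.
\item $\vol(H)$ and $\Delta(H\cup_YW)$ are at most $C(L)\vol(W)$.
\item Every class in $H^1(Y;\Z/4)$ which extends over $W$ extends over $H$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Lemmas \ref{poly} and \ref{hyp} with $\eta$ small. On $S$ put $r=d(o,\cdot)-\log(2D)$, and remove the ball $r<L$. On $L\le r\le L+2000$, the metric is $(1+2\eta)$-bilipschitz to $dr^2+e^{2r}g_Y$. Replace it by this metric. The charts remain $C\eta$-charts. For large $L$ the new collar has smooth $\eta$-charts and curvature within $\epsilon$ of $-1$, because $Y$ has bounded geometry.

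Apply Lemma \ref{smooth}, keep the component containing $Y$, and orient it so that $\partial H=\partial W$. This gives (1), (3) and the bound on volume. Join $H$ to $W$ by a collar of length one which interpolates between their metrics. The resulting closed manifold has volume at most $C(L)\vol(W)$, and bounds on curvature and injectivity radius which are independent of $W$. Lemma \ref{thick} gives the rest of (2).
\end{proof}

\noindent\textit{Proof of Theorem.} The upper bound is Lemma \ref{upper}. For the lower bounds, fix $0<\epsilon<1/2$. The manifolds $W$ of Lemma \ref{tube}, for all $a$ and all large $P$, form a single family of bounded geometry. So we can fix one $L$ for which Lemmas \ref{tube} and \ref{cap} both apply. The collars match, and
\[
M=T\cup_YH
\]
is a closed connected oriented Riemannian manifold with $\vol(M)\le CV$. Its curvature lies in $[-C,-ca^2]$, and within $\epsilon$ of $-1$ if $a=1$.

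Let $M'=H\cup_Y(-W)$. Glue $Z\times[0,1]$ to $M'\times[0,1]$ along the copies of $W\times\{1\}$. The result is a cobordism $U$ from $Z\sqcup M'$ to $M$. By Lemma \ref{cap}(3), the class $\xi$ on $Z$ extends over $U$. Now $U$ is homotopy equivalent to $M'\cup_YT$, which is obtained from $M'$ by attaching two cells. Its Betti numbers with any rank one coefficients are therefore at most $C\Delta(M')\le CV$. By \eqref{defect} and Lemma \ref{rho},
\[
|\rho(M,\xi)-\rho(Z,\xi)|\le|\df(U,\xi)|+|\rho(M',\xi)|\le CV .
\]
We have $V\le P^{1-1/k+o(1)}$ for every $a$. Lemmas \ref{rho} and \ref{lens} now give
\[
\Delta(M)\ge c\,|\rho(M,\xi)|\ge c\kappa^kP=P^{1-o(1)}.
\]
Rescale $M$ by a bounded factor so that $K\ge-1$. Since $\Delta(M)\to\infty$ as $P\to\infty$, Lemma \ref{upper} shows that $\vol(M)\to\infty$. It remains to choose $a$.

For (1), take $a=1/\log P$. Then $V\le C\kappa^{-1}(\log P)^{k-1}$. This is at most $C(\log P)^{n-3}$ in general, and at most $C\log P$ when $n=5$. Since $P$ can be any large power of $2$, the lower bounds hold for all large $v$.

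For (2), take $a=1/p$. Then $K\le-c/p^2$, and $\vol(M)^p\le P^{1-1/k+o(1)}$, which is less than $\Delta(M)$ for large $P$.

For (3), take $a=1$ and choose $\epsilon$ with $(1-\epsilon)/(1+\epsilon)\ge\delta$. Scaling the metric tensor by $1+\epsilon$ puts the curvature in $[-1,-\delta]$. Here $\vol(M)\le P^{(k-1)/k+o(1)}$, and $k/(k-1)=(n-1)/(n-3)$. \hfill $\Box$\\

\end{document}
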